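# The cutoff time of a random Cayley graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cutoff time of the random walk on an arbitrary finite group $G$ with $k$ uniformly random generators. Throughout the Aldous–Diaconis range it is
$$\max\Big\{\frac{\log|G|}{\log k},\ \max_{H\le G}\frac{\log|H/H'|}{\log\big(1+k|G:H|/\log|H/H'|\big)}\Big\},$$
and this is also the asymptotic diameter. We also prove cutoff, at an explicit time, for all groups with $k\gg\log|G|/\log\log|G|$, provided that $\log k\ll\log|G|$ and that $k$ exceeds the minimal number of generators by a constant factor. The main tool is a theorem on finite groups: the irreducible representations of small degree are obtained from a short list by twisting with linear characters and inducing.

## 1. Introduction

Let $G$ be a finite group, let $\ell=\log|G|$, and let $Z=(Z_1,\dots,Z_k)$ be independent uniform elements of $G$. The walk $X_t$ starts at the identity. At rate one it picks a uniform *letter* $a\in[k]$ and multiplies on the right by $Z_a^{\pm1}$ with a uniform sign (undirected case) or by $Z_a$ (directed case). All our results hold in both cases.

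Let $\mu_t$ be the law of $X_t$ given $Z$, let $\pi$ be uniform on $G$, and put $t_{\rm mix}(\beta)=\inf\{t:\|\mu_t-\pi\|_{\rm TV}\le\beta\}$. Along a sequence of pairs $(G,k)$, there is *cutoff* at a deterministic time $\tau$ if $t_{\rm mix}(\beta)/\tau\to1$ in probability for every $\beta\in(0,1)$. We write "whp" for "with probability tending to one".

### Previous results

Aldous and Diaconis [AD] conjectured that cutoff occurs whenever $k\gg\ell$ and $\log k\ll\ell$, at a time depending only on $k$ and $|G|$. In this range the mixing time lies asymptotically between
$$\frac{\ell}{\log k}\qquad\text{and}\qquad\frac{\ell}{\log(k/\ell)}.\tag{1}$$
The upper bound is due to Dou–Hildebrand [DH] and Roichman [Ro]; see also [HO1].

The cutoff time has been found for several families:

- $\mathbb Z_2^N$, by Wilson [Wi];
- abelian groups and unitriangular groups, by Hermon and Olesker-Taylor [HO1, HO2], who showed that the time does depend on the structure of the group;
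- nilpotent groups of bounded rank and class, by Hermon and Huang [HH];
- dihedral groups of order twice a prime and, for $k\gg\ell$, virtually abelian groups, by Huang and Rao [HR].

Recently Zhu [Zh] proved that cutoff occurs for every group when $k\ge2^{14}\ell$ and $\log k\ll\ell$. The cutoff time there is implicit: it is the time at which the expected entropy of the walk on $G$ comes close to $\ell$. This leaves open where the time lies in (1) for a given group, and what happens for smaller $k$.

### New results

For $H\le G$, let $H'$ be the commutator subgroup, $\widehat H$ the group of linear characters, and $\alpha(H)=\log|H/H'|$. Define
$$T=T(G,k)=\max\Big\{\frac{\ell}{\log k},\ \max_{H\le G}T_H\Big\},\qquad T_H=\frac{\alpha(H)}{\log\big(1+k|G:H|/\alpha(H)\big)},$$
with $T_H=0$ if $\alpha(H)=0$. Note that $T_H$ increases with $\alpha(H)$ and decreases with $|G:H|$.

**Theorem 1.** *Suppose that $T\to\infty$ and $T=o(k)$. Then there is cutoff at time $T$, and the Cayley graph has diameter $(1+o(1))T$ whp. The hypothesis holds for every sequence of groups with $k\gg\ell$ and $\log k\ll\ell$.*

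Thus the only obstruction to mixing at the optimal time $\ell/\log k$ is a subgroup of small index with a large abelianization. Here are three consequences.

* If $\ell\ll k\le\ell^{O(1)}$, the cutoff time is the upper bound in (1), as Aldous and Diaconis predicted, if and only if there are subgroups $H$ with $|H/H'|=|G|^{1-o(1)}$ and $|G:H|=(k/\ell)^{o(1)}$.
* If $G=\mathbb Z_p\rtimes\mathbb Z_m$ with a faithful action and $m\le\ell$, then $T\sim\ell/\log(km/\ell)$ in the Aldous–Diaconis range. This interpolates between the bounds in (1). The dihedral case is $m=2$.
* Symmetric groups and nonabelian simple groups have cutoff at $\ell/\log k$ whenever $\log k\ll\ell\ll k\log k$. Indeed, a subgroup of index $m>2$ gives a faithful action, so $|G|\le m!$ and $m\ge\ell/\log\ell$.

When the mixing time is of order $k$ or more, a finer formula is needed. Let $H\le G$, let $\Omega=H\backslash G$, and let $K$ be the kernel of the action of $G$ on $\Omega$. For $\lambda\in\widehat H$ and $u\in\mathbb Z^\Omega$, define a character of $K$ by
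$$\lambda^u(v)=\prod_{Hg\in\Omega}\lambda(gvg^{-1})^{u(Hg)}.$$
For a $G$-invariant subgroup $I\le\mathbb Z^\Omega$, put
$$\Lambda(H,I)=\{\lambda\in\widehat H:\lambda^u=1\text{ for all }u\in I\}.$$
Let $W_s$ be the rate-one simple random walk on $\mathbb Z^\Omega$, with only positive steps in the directed case. Let $h_I(s)$ be the entropy of $W_s$ modulo $I$. Call $(H,I)$ *admissible* if $|G:H|\le k^{0.01}$ and $I\ne\mathbb Z^\Omega$, and define
$$T^\sharp=\inf\big\{t\ge0:\ k\,h_I(t/k)\ge\log|\Lambda(H,I)|\text{ for all admissible }(H,I)\big\}.$$
The pairs with $H=G$ give the entropic times of [HO1]. Let $\operatorname{rk}(G)$ be the minimal number of generators of $G$.

**Theorem 2.** *Suppose that $k\to\infty$, $\ell=o(k\log k)$, and $k\ge(1+c)\operatorname{rk}(G)$ for a fixed $c>0$. Then $(t_{\rm mix}(\beta)-T^\sharp)/k\to0$ in probability for every $\beta\in(0,1)$. If also $\log k=o(\ell)$, there is cutoff. It occurs at $T^\sharp$ if $\liminf T^\sharp/k>0$, and at $T$ if $T^\sharp=o(k)$.*

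This range goes down to $k\gg\log|G|/\log\log|G|$. We also obtain the optimal condition that involves only $k$ and $|G|$.

**Theorem 3.** *If $k-\log_2|G|\to\infty$ and $\log k=o(\ell)$, there is cutoff. Moreover, if $|G|\le2^N$, then whp the mixing time of $G$ is at most $1+o(1)$ times that of $\mathbb Z_2^N$ with $k$ random generators.*

The first hypothesis is needed even for $k$ random elements to generate an elementary abelian $2$-group whp. The second assertion is Wilson's conjecture [Wi, Conjecture 7], as formulated in [HO1], where it is proved for nilpotent groups. Zhu [Zh] has announced a proof of that assertion for all groups as work in preparation.

These results rest on the following theorem. Let $R_D(G)$ be the number of irreducible complex representations of degree at most $D$, and let $A_D(G)=\max_{|G:H|\le D}|H/H'|$.

**Theorem 4.** *There is an absolute constant $C$ with the following property. For every finite group $G$ and integer $D\ge2$, there is a list $\mathcal L$ of at most $\exp\big(C(\sqrt\ell+D)\log^2D\big)$ pairs $(H,\psi)$, with $\psi$ a representation of $H\le G$ and $|G:H|\dim\psi\le D$, such that every irreducible representation of $G$ of degree at most $D$ has the form*
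$$\operatorname{Ind}_H^G(\psi\otimes\lambda),\qquad(H,\psi)\in\mathcal L,\quad\lambda\in\widehat H.$$
*In particular, $R_D(G)\le A_D(G)\exp\big(C(\sqrt\ell+D)\log^2D\big)$.*

Conversely, $R_D\ge A_D/D$ by Frobenius reciprocity. Abelianizations of subgroups appear as an obstruction to expansion in Lubotzky–Weiss [LW]. Representation growth and abelianization growth are compared by Jezernik [Je], who also counts through primitive representations and Jordan's theorem. What we need here is a bound with the same $D$ on both sides and no dependence on $\operatorname{rk}(G)$.

We do not treat $k=O(\ell/\log\ell)$, where [HO1, HO2, HH, HR] have results for their families. Nor do we determine the cutoff window.

### Cited results and conventions

Besides standard representation theory and probability, we use the following results. The first three depend on the classification of finite simple groups.

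* **(F1)** A finite subgroup of $GL_D(\mathbb C)$ has an abelian normal subgroup of index at most $D^{CD}$ [Co].
* **(F2)** A finite group $Q$ has at most $C|Q|^{3/2}$ maximal subgroups [LPS].
* **(F3)** $G$ has at most $2(\log_2|G|)^2n^{\operatorname{rk}(G)+2}$ maximal subgroups of index $n$ [Lu].
* **(F4)** Rate-one simple random walk on a connected regular graph with $q$ vertices has return probability at most $1/q+C/\sqrt s$ at time $s$ [AF, Chapter 6].
* **(F5)** For every square matrix $M$, $\operatorname{tr}(e^Me^{M^*})\le\operatorname{tr}e^{M+M^*}$ [Be]. For Hermitian $M,M_1$, $\operatorname{tr}e^{M+M_1}\le\operatorname{tr}(e^Me^{M_1})$ (Golden–Thompson).

The letter $C$ denotes absolute constants. Representations are unitary, $d_\rho$ is the degree, and $\|\cdot\|$ on matrices is the Hilbert–Schmidt norm. We put $\hat\nu(\rho)=\sum_g\nu(g)\rho(g)$. If $0\le\nu\le\mu_t$, then Cauchy–Schwarz and Plancherel give
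$$\|\mu_t-\pi\|_{\rm TV}\le1-\nu(G)+\frac12\Big(\sum_{\rho\ne1}d_\rho\|\hat\nu(\rho)\|^2\Big)^{1/2},\tag{2}$$
where the sum is over nontrivial irreducible representations.

## 2. Representations of small degree

We prove Theorem 4, assuming $G\ne1$.

**Lemma 2.1.** *For every $\Gamma\le G$ there is a set $\Sigma(\Gamma)$ of at most $D^{C\sqrt\ell}$ nontrivial irreducible representations of $\Gamma$ with the following property. If $\rho$ is an irreducible representation of $\Gamma$ with $2\le d_\rho\le D$, then $\rho\otimes\bar\rho$ contains a member of $\Sigma(\Gamma)$.*

*Proof.* Let $\mathcal X$ be a nonempty set of irreducible representations of a common degree $d\in[2,D]$, closed under complex conjugation. Let $p$ be the maximum, over nontrivial irreducible $\sigma$, of the fraction of $\rho\in\mathcal X$ with $\sigma\subset\rho\otimes\bar\rho$. We bound $p$ from below.

Put $j=\lceil\sqrt\ell\rceil$ and define a Markov chain $\tau_0=1,\tau_1,\dots,\tau_{2j}$. At step $i$, choose $\rho_i\in\mathcal X$ uniformly. Then choose an irreducible constituent $\tau_i$ of $\tau_{i-1}\otimes\rho_i$, with probability proportional to its multiplicity times its degree. Let $f$ be the average of $\chi_\rho/d$ over $\mathcal X$. It is real and $f(1)=1$, so
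$$\mathbb P(\tau_{2j}=1)=\frac1{|\Gamma|}\sum_{g\in\Gamma}f(g)^{2j}\ge e^{-\ell}.$$

Say that step $i$ *splits* if $\tau_{i-1}\otimes\rho_i$ is reducible. A step that does not split multiplies the degree by $d$. Every step divides the degree by at most $d$, since $\tau_{i-1}\subset\tau_i\otimes\bar\rho_i$. Hence $\tau_{2j}=1$ forces at least $j$ steps to split.

We have $\langle\chi_\tau\chi_\rho,\chi_\tau\chi_\rho\rangle=\langle|\chi_\tau|^2,|\chi_\rho|^2\rangle$. So $\tau\otimes\rho$ is reducible exactly when $\tau\otimes\bar\tau$ and $\rho\otimes\bar\rho$ share a nontrivial constituent. Since $\tau_{i-1}\otimes\bar\tau_{i-1}$ has at most $d^{4j}$ constituents, each step splits with conditional probability at most $pd^{4j}$. Therefore
$$e^{-\ell}\le\binom{2j}{j}(pd^{4j})^j,\qquad\text{so}\qquad p\ge p_0:=\tfrac14D^{-4j}e^{-\ell/j}.$$

Now start with all irreducible representations of degree $d$. Repeatedly choose a most popular $\sigma$ and remove those $\rho$ with $\sigma\subset\rho\otimes\bar\rho$. The remaining set stays closed under complex conjugation, and it is empty after $\lceil(\ell+1)/p_0\rceil$ rounds. Do this for each $d\le D$. ∎

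**Lemma 2.2.** *There is a family $\mathcal K$ of at most $\exp(C\sqrt\ell\log^2D)$ normal subgroups of $G$, each of index at most $D^{CD}$, with the following property. Every irreducible $\rho$ of degree at most $D$ can be written as $\operatorname{Ind}_H^G\psi$, where $H$ contains some $K\in\mathcal K$ and $\psi(K)$ consists of scalars.*

*Proof.* **Step 1: making the image abelian.** Given $\rho$, we construct normal subgroups $G=N_0\ge N_1\ge\cdots$, all containing $\ker\rho$. By Clifford's theorem, the irreducible constituents of $\rho|_{N_i}$ have a common degree. Stop if this degree is $1$.

Otherwise take a constituent $\theta$, and take $\sigma\in\Sigma(N_i)$ contained in $\theta\otimes\bar\theta$. Let $N_{i+1}$ be the intersection of the $G$-conjugates of $\ker\sigma$. It contains $\ker\rho$. It also fixes a subspace of dimension at least $2$ in $\theta\otimes\bar\theta$, so $\theta|_{N_{i+1}}$ is reducible. The common degree therefore drops by a factor of at least $2$.

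After at most $\log_2D$ steps we reach a normal subgroup $N\ge\ker\rho$ with $\rho(N)$ abelian. It is determined by the successive choices of $\sigma$. So at most $\exp(C\sqrt\ell\log^2D)$ subgroups $N$ arise as $\rho$ varies.

**Step 2: bounding the index.** For each such $N$, the group $G/N$ is a quotient of a finite subgroup of $GL_D(\mathbb C)$. By (F1) it has an abelian normal subgroup $A$ of index at most $D^{CD}$ that is generated by $D$ elements. Fix one such $A$ for each $N$. Let $\mathcal K$ consist of the preimages in $G$ of the power subgroups $A^j$, for $1\le j\le D^2$. Since $|A:A^j|\le D^{2D}$, the size and index bounds hold.

Now let $\rho$ and $N$ be as in Step 1. By Clifford theory, $\rho=\operatorname{Ind}_H^G\psi$ with $N\le H$ and $\psi(N)$ scalar. Choose such a pair with $H$ minimal. Then $\psi$ is primitive, because scalars preserve every block of a system of imprimitivity. Hence every abelian normal subgroup of $\psi(H)$ is scalar.

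The orbits of $A$ on $H\backslash G$ have a common size $j_1$, and $A$ induces a regular permutation group on each orbit. Thus $A^{j_1}\le H/N$. Let $E$ be the image under $\psi$ of the preimage of $A^{j_1}$ in $H$.

The group $E$ is normal in $\psi(H)$ and its commutators are scalar. Its centre $E_0$ is abelian and normal in $\psi(H)$, so it too is scalar. Each $x\in E\setminus E_0$ is conjugate to $\zeta x$ for some scalar $\zeta\ne1$, and so has trace zero. Representatives of $E/E_0$ are therefore pairwise orthogonal in the Hilbert–Schmidt inner product. Hence $j_2:=|E/E_0|\le(\dim\psi)^2$.

It follows that $\psi$ is scalar on the preimage of $A^{j_1j_2}$, and $j_1j_2\le|G:H|(\dim\psi)^2\le D^2$. ∎

**Lemma 2.3.** *A finite group $Q$ has, up to conjugacy, at most $|Q|^{1+2\log_2D}$ irreducible homomorphisms $Q\to PGL_e(\mathbb C)$ with $e\le D$.*

*Proof.* Each class in $H^2(Q,\mathbb C^\times)$ accounts for at most $|Q|$ of them, since the twisted group algebra has dimension $|Q|$. So it suffices to show that at most $|Q|^{2\log_2D}$ classes are afforded by projective representations of degree at most $D$. A class is determined by its restrictions to one Sylow subgroup for each prime. We may therefore assume that $Q$ is a $p$-group.

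A projective representation of $Q$ lifts to a finite central extension. This extension is nilpotent, so its irreducible representations are monomial. Hence some subgroup of $Q$ of index at most $D$ fixes a line, and the class is trivial on that subgroup. The subgroup ends a chain $Q=Q_0>\dots>Q_j$ with $j\le\log_2D$, in which each term is normal of index $p$ in the previous one. There are at most $|Q|^{\log_2D}$ such chains.

Since $H^2(\mathbb Z_p,\mathbb C^\times)=0$, the Hochschild–Serre sequence embeds the kernel of restriction from $Q_i$ to $Q_{i+1}$ in $H^1(\mathbb Z_p,\widehat{Q_{i+1}})$. This group has order at most $|Q|$. So each chain accounts for at most $|Q|^{\log_2D}$ classes. ∎

*Proof of Theorem 4.* Fix $K\in\mathcal K$ and let $Q=G/K$. A subgroup $H/K$ of index at most $D$ is reached by passing to a maximal subgroup at most $\log_2D$ times. By (F2) there are at most $(2|Q|)^{C\log D}$ such subgroups.

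An irreducible representation $\psi$ of $H$ that is scalar on $K$ defines an irreducible homomorphism from $H/K$ to a projective linear group. The conjugacy class of this homomorphism determines $\psi$ up to a twist by $\widehat H$. Put into $\mathcal L$ one pair $(H,\psi)$ for each class that occurs in Lemma 2.2. The bound follows from Lemmas 2.2 and 2.3, since $\log|Q|\le CD\log D$. ∎

## 3. Letters used once

Letters used exactly once were exploited in [DH, Ro]. The next lemma measures how much of their *order* is seen by a representation of degree $d$.

**Lemma 3.1.** *Let $U\subset[k]$ with $|U|\ge k/2$, let $1\le n\le k/4$, and fix $g_0,\dots,g_n\in G$. Let $\nu$ be the law, given $Z$, of $g_0Z_{a_1}g_1\cdots Z_{a_n}g_n$, where $(a_1,\dots,a_n)$ is a uniform sequence of distinct elements of $U$. Then every nontrivial irreducible $\rho$ of degree $d$ satisfies*
$$\mathbb E\|\hat\nu(\rho)\|^2\le d\Big(\frac{4(1+n/d)}{k}\Big)^n.\tag{3}$$

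*Proof.* The left side equals $\mathbb E\operatorname{tr}(\rho(X)\rho(\tilde X)^*)$, where $X$ and $\tilde X$ come from two independent sequences. If these use different sets of letters, the expectation over $Z$ vanishes, since $\mathbb E\rho(Z_a)=0$.

Otherwise, relabel the first sequence as $1,\dots,n$ and the second as $\sigma(1),\dots,\sigma(n)$. Each $\sigma\in S_n$ occurs with probability at most $(4/k)^n$. Put $\sigma(0)=0$ and read indices modulo $n+1$. Schur orthogonality says that
$$\mathbb E\,\rho(Z_a)_{ij}\overline{\rho(Z_a)_{i'j'}}=\delta_{ii'}\delta_{jj'}/d.$$
So the expectation over $Z$ equals
$$d^{-n}\sum_{i_0,j_0,\dots,i_n,j_n}\ \prod_{r=0}^n\rho(g_r)_{j_r,\,i_{r+1}}\ \overline{\rho(g_r)_{j_{\sigma(r)},\,i_{\sigma(r+1)}}}.$$

Let $\gamma$ be the cycle $r\mapsto r+1$. The sum factors into traces of unitary matrices, one for each cycle of $(\sigma\gamma\sigma^{-1})^{-1}\gamma$. Each trace has modulus at most $d$. The map $\sigma\mapsto(\sigma\gamma\sigma^{-1})^{-1}\gamma$ is injective, because $\sigma(0)=0$. Hence
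$$\mathbb E\|\hat\nu(\rho)\|^2\le\Big(\frac4{kd}\Big)^n\sum_{\tau\in S_{n+1}}d^{\operatorname{cyc}(\tau)}=\Big(\frac4{kd}\Big)^nd(d+1)\cdots(d+n),$$
which gives (3). ∎

**Lemma 3.2.** *Let $1\le n\le k/4$. Let $\mathcal E$ be the event that, by time $t$, at least $n$ letters have been used exactly once and at least $k/2$ letters have not been used. Then $\nu(g)=\mathbb P(X_t=g,\ \mathcal E\mid Z)$ satisfies (3).*

*Proof.* In the undirected case, attach to every letter an independent sign, to be applied at its first use. On $\mathcal E$, let $U$ consist of the unused letters and the $n$ earliest letters that are used exactly once.

Condition on the jump times, the attached signs, the set $U$, the positions of these $n$ steps, and all the other steps. By exchangeability, the $n$ hidden letters form a uniform sequence of distinct elements of $U$. Inverting some of the $Z_a$ does not change their law. So Lemma 3.1 applies, with $g_0,\dots,g_n$ depending only on $(Z_a)_{a\notin U}$. Now average, using the convexity of $\|\cdot\|^2$. ∎

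## 4. Proof of Theorem 1

The last assertion follows from $\ell/\log k\le T\le\ell/\log(1+k/\ell)$. For the rest, fix $\varepsilon\in(0,1/2)$.

We use the following form of Schreier rewriting. Let $H\le G$, and choose coset representatives $r(x)$ for $x\in H\backslash G$, with $r(H)=1$. A word in given elements $z_i^{\pm1}$ traces a path from $H$ in the graph with edges $x\to xz_i$. Its value $g$ is the product of the elements $(r(x)z_ir(xz_i)^{-1})^{\pm1}\in H$ along the path, times the representative of the endpoint. Consequently:

**(S)** *The coset $H'g$ is determined by the endpoint of the path and the net number of crossings of each edge.*

**Lower bound.** Let $n=\lfloor(1-\varepsilon)T\rfloor$. We show that, for every $Z$, the ball of radius $n$ has $o(|G|)$ elements. If $T=\ell/\log k$, this holds because $(2k+1)^n=o(|G|)$.

Otherwise $T=T_H$ for some $H$. Write $m=|G:H|$, $\alpha=\alpha(H)$ and $x=km/\alpha$. Then $x\log(1+x)=km/T\to\infty$, so $x\to\infty$ and $\alpha\to\infty$. By (S), the ball meets at most $m\binom{2km+n}{n}$ of the $me^{\alpha}$ cosets of $H'$. Moreover,
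$$\log\binom{2km+n}{n}\le n\log\frac{3ekm}{n}=(1-\varepsilon+o(1))\,T\log(1+x)=(1-\varepsilon+o(1))\,\alpha.$$
This proves the claim, and with it the lower bound on the diameter. By time $(1-2\varepsilon)T$ the walk has made at most $n$ steps whp, so its distance from uniform is $1-o(1)$.

**Upper bound.** Now let $n=\lceil(1+\varepsilon)T\rceil$. We claim that, eventually,
$$\sum_{\rho\ne1}d_\rho^2\Big(\frac{4(1+n/d_\rho)}{k}\Big)^n\le e^{-T}.\tag{4}$$

Put $\delta=\varepsilon/8$. If $d_\rho>n^{1-\delta}$, then $4(1+n/d_\rho)\le k^{2\delta}$. Since $\sum d_\rho^2=|G|\le k^T$, these terms contribute at most $k^{T-(1-2\delta)n}\le k^{-\varepsilon T/2}$.

Next fix $d\le n^{1-\delta}$ and put $L=\log(kd/T)$. Then $L\to\infty$, and the estimates below are uniform in $d$. If $|G:H|\le d$, then
$$\alpha(H)\le T\log(1+kd/T)=(1+o(1))TL.$$
This is clear if $\alpha(H)\le T$, and otherwise it follows from $T_H\le T$.

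Since $\ell\le T\log k\le T(\log T+L)$, we also have $(\sqrt\ell+d)\log^2d=o(TL)$. Theorem 4, together with $R_1=A_1$, therefore gives $R_d(G)\le e^{(1+o(1))TL}$. So the representations of degree $d$ contribute at most
$$d^2R_d(G)\Big(\frac{8n}{kd}\Big)^n\le e^{-(\varepsilon-o(1))TL}.$$
Summing over $d$ proves (4).

At time $t=(1+2\varepsilon)T$, the number of letters used exactly once is binomial with mean $te^{-t/k}\sim t$, and only $o(k)$ letters have been used whp. So $\mathbb P(\mathcal E)\to1$. Lemma 3.2, (2) and (4) give $\mathbb E\|\mu_t-\pi\|_{\rm TV}\to0$.

**Diameter.** Apply Lemma 3.1 with all $g_i=1$ and with $U$ the first $\lceil k/2\rceil$ letters. By (4), Plancherel and Markov's inequality, whp the products of $n$ of these generators form a set $B$ of density at least $1-e^{-T/2}$.

Given such a $B$, the probability that some $g\in G$ has $gZ_a^{-1}\notin B$ for all $a\notin U$ is at most $k^Te^{-T\lfloor k/2\rfloor/2}=o(1)$. So the diameter is at most $n+1$ whp. ∎

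## 5. Proof of Theorem 2

Assume the hypotheses of Theorem 2 and put $D=\lfloor k^{0.01}\rfloor$. All estimates are for large $k$. The numerical exponents have no special significance.

For a subgroup $H$ of index $m\le D$, we keep the notation $\Omega$ and $K$ from the introduction. Since $|G/K|\le m!$, we can fix a subgroup $F$, generated by at most $m^2$ elements, with $KF=G$. Every coset of $K$ contains a word of length at most $m!$ in these generators.

### 5.1. Two consequences of the generation hypothesis

**Lemma 5.1.** *There is $c_1>0$, depending only on $c$, such that every admissible pair satisfies*
$$h_I(D/2)\ge k^{-1}\log|\Lambda(H,I)|+c_1.$$
*In particular, $T^\sharp\le kD/2$.*

*Proof.* Let $q=|\mathbb Z^\Omega/I|$, and suppose first that $q<\infty$. The group $G\times\{\pm1\}$ preserves $I$ and permutes the signed basis vectors transitively. So the undirected walk modulo $I$ is simple random walk on a connected regular graph. In both the directed and undirected cases, the collision probability of $W_s$ modulo $I$ is the return probability of this walk at time $2s$. Entropy is at least minus the logarithm of the collision probability, so (F4) gives
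$$h_I(D/2)\ge-\log\big(1/q+C/\sqrt D\big).$$

If $q>k^{0.001}$, the right side exceeds $\ell/k+1$, which suffices. The same bound holds for $q=\infty$, by passing to the quotient by $I+j\mathbb Z^\Omega$ for large $j$. If $q\le k^{0.001}$, the right side is $\log q-o(1)$, and we must bound $|\Lambda(H,I)|$.

The group $G$ is generated by $F$ and $\operatorname{rk}(G)$ elements $v_i\in K$. Hence $H$ is the product of $F\cap H$ and the normal closure of the $v_i$. So $\lambda\in\Lambda(H,I)$ is determined by its restriction to $F\cap H$ and by the characters $u\mapsto\lambda^u(v_i)$ of $\mathbb Z^\Omega/I$.

The group $F\cap H$ is generated by at most $m^3$ elements. The $q$-th power of $\lambda$ is trivial on $K$, so the order of $\lambda$ divides $q\,m!$. Therefore
$$|\Lambda(H,I)|\le q^{\operatorname{rk}(G)}(q\,m!)^{m^3}\le q^{k/(1+c)+o(k)}.$$
Since $q\ge2$, the lemma follows. ∎

**Lemma 5.2.** *Whp, $\|\hat\mu_t(\rho)\|_{\rm op}\le\exp(-tk^{-0.1})$ for all $t\ge0$ and all nontrivial irreducible $\rho$ of degree at most $D$.*

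*Proof.* It suffices to show that $\frac1{2k}\sum_a|\rho(Z_a)v-v|^2\ge k^{-0.1}$ for all such $\rho$ and all unit vectors $v$. Put $\eta=k^{-0.04}$ and $j=\lfloor2k^{0.98}\rfloor$. For each $\rho$, fix an $\eta$-net of the unit sphere with at most $(3/\eta)^{2D}$ points. If the inequality fails, then for some $\rho$ and some net point $v_0$, all but $j$ generators lie in
$$B=\{g:|\rho(g)v_0-v_0|\le3\eta\}.$$

The probability that this happens for some $B$ of density at most $k^{-0.01}$ is at most $|G|(3/\eta)^{2D}2^kk^{-0.01(k-j)}$. This is $o(1)$, because $\ell=o(k\log k)$.

Suppose that $B$ has larger density. It is symmetric and contains $1$, so every element of $\langle B\rangle$ is a product of at most $3|G|/|B|$ elements of $B$. Such an element moves $v_0$ by at most $9k^{-0.03}<1$. Since $\sum_g\rho(g)v_0=0$, the subgroup $\langle B\rangle$ is proper. So all but $j$ generators lie in a maximal subgroup. By (F3), this has probability at most
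$$2(\log_2|G|)^2\binom kj\sum_{n\ge2}n^{\operatorname{rk}(G)+2-(k-j)}=o(1).\qquad∎$$

### 5.2. The walk modulo $H'$

Fix $H$ of index $m\le D$ and a time $t=sk$ with $s\le D$. Write $Z_a=V_aB_a$, where $B_a\in F$ is a word of length at most $m!$ that depends only on $KZ_a$. The $V_a$ are independent and uniform in $K$, and they are independent of $B=(B_a)$.

We construct the walk from independent Poisson clocks $N^\pm_{x,a}$, indexed by $x\in\Omega$ and $a\in[k]$. In the undirected case both have rate $1/(2k)$. In the directed case their rates are $1/k$ and $0$. Let $Y$ be the projection of the walk to $\Omega$.

- The clock $N^+_{x,a}$ runs only while $Y=x$, and it triggers a step by $Z_a$.
- The clock $N^-_{x,a}$ runs only while $Y=xB_a$, and it triggers a step by $Z_a^{-1}$.

The resulting sequence of signed letters depends only on the clocks and on $B$.

Let $w_a(x)$ be the net number of crossings of the edge $x\to xZ_a$ by time $t$, so that $w_a\in\mathbb Z^\Omega$. Let $f$ be the word of the walk evaluated at $B$ in place of $Z$. Moving all the $V_a$ to the left gives
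$$X_t=vf,\qquad v\in K,\qquad\lambda(v)=\prod_a\lambda^{w_a}(V_a)\quad(\lambda\in\widehat H).\tag{5}$$

Put $w^0_a(x)=N^+_{x,a}(t/m)-N^-_{x,a}(t/m)$, where the clocks are read in their own running time. The vectors $w^0_a$ are independent copies of $W_s$, and they are independent of $Z$. Let $\mathcal R$ be the event that the walk makes at most $k^2/2$ steps and that $\sum_a\|w_a-w_a^0\|_1\le k^{0.82}$. On $\mathcal R$, the difference $w-w^0$ lies in a fixed set of at most $\exp(k^{0.83})$ elements.

For $I\le\mathbb Z^\Omega$, let $p_I(u)=\mathbb P(W_s\in u+I)$ and $J_I=-\sum_a\log p_I(w_a^0)$.

**Lemma 5.3.** *Uniformly in $H$, $I$ and $s\le D$,*
$$\mathbb P(\mathcal R^c)\le e^{-k^{0.57}},\qquad\mathbb P\big(J_I<kh_I(s)-k^{0.8}\big)\le e^{-k^{0.57}},\qquad\mathbb P\big(J_I>kh_I(s)+k^{0.8}\big)=o(1).$$

*Proof.* By Chernoff's bound, except with probability $m^2e^{-k/(8m)}$, every pair $x,y\in\Omega$ has at least $k/(2m)$ letters $a$ with $xZ_a=y$. In that case $Y$ is refreshed to the uniform law at rate $1/2$. So from any starting point its distance from uniform after time $r$ is at most $e^{-r/2}$.

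The time spent at $y$ during $[0,t]$ then has mean $t/m+O(1)$. Its Doob martingale along integer times has bounded increments. By Azuma's inequality, all these occupation times lie within $k^{0.8}$ of $t/m$, except with probability $\exp(-k^{0.58})$.

The clocks that run at $y$ have total rate one. Except with probability $\exp(-k^{0.7})$, they ring at most $4k^{0.8}$ times at running times within $k^{0.8}$ of $t/m$. Since $4mk^{0.8}\le k^{0.82}$ and the number of steps is Poisson with mean $t\le k^{1.01}$, the first bound follows.

For the other two bounds, let $\xi=-\log p_I(W_s)$, so that $0\le\xi\le-\log p_0(W_s)$. The function $\theta(u)=3^{-m}2^{-\|u\|_1}$ is a probability distribution on $\mathbb Z^\Omega$. Hence
$$\mathbb P\big(p_0(W_s)\le e^{-y}\theta(W_s)\big)\le e^{-y}\qquad(y\ge0).$$
It follows that $\mathbb E\xi^2=O((m+s)^2)=O(k^{0.02})$. Chebyshev's inequality gives the third bound. Since the summands of $J_I$ are nonnegative, $\mathbb P(J_I\le\mathbb EJ_I-y)\le\exp(-y^2/(2k\mathbb E\xi^2))$, which gives the second. ∎

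### 5.3. Lower bound

Fix $\varepsilon>0$ and suppose that $t=sk=T^\sharp-\varepsilon k\ge0$. By the definition of $T^\sharp$, some admissible pair has $kh_I(s+\varepsilon/2)<\log|\Lambda|$, where $\Lambda=\Lambda(H,I)$.

The increment $h_I(r+\varepsilon/2)-h_I(r)$ is the mutual information between $W_{\varepsilon/2}$ and $W_{r+\varepsilon/2}$, both taken modulo $I$. It is therefore nonincreasing in $r$. By Lemma 5.1, its value at $r=s$ is at least $c_1/\lceil D/\varepsilon\rceil$. Hence
$$\log|\Lambda|\ge kh_I(s)+k^{0.98}.\tag{6}$$

Let $H_I=\bigcap_{\lambda\in\Lambda}\ker\lambda$, a subgroup of index $m|\Lambda|$ in $G$. By (5), given $Z$, the coset $H_IX_t$ is determined by $(w_a\bmod I)_a$ and by $H'f$.

Work on the event $\mathcal R\cap\{J_I\le kh_I(s)+k^{0.8}\}$, which holds whp. There $(w_a^0\bmod I)_a$ takes at most $\exp(kh_I(s)+k^{0.8})$ values. Also $f$ has length at most $k^2m!$ in the generators of $F$. By (S), the coset $H'f$ takes at most $m(2k^2m!+1)^{m^3}\le\exp(k^{0.05})$ values.

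So whp $X_t$ lies in a set, determined by $Z$, of at most $\exp(kh_I(s)+k^{0.84})$ cosets of $H_I$. By (6), this set has density $o(1)$. Hence $\|\mu_t-\pi\|_{\rm TV}\to1$ in probability.

### 5.4. Upper bound

Fix $\varepsilon\in(0,1/4)$ and let $t=sk=T^\sharp+\varepsilon k$, so that $s\le D$. We first apply the truncated second moment method of [HO1] to one subgroup at a time.

**Lemma 5.4.** *For each $H$ of index at most $D$ there is a measure $0\le\nu_H\le\mu_t$, depending on $Z$, such that*
$$\mathbb E[1-\nu_H(G)]\le e^{-k^{0.56}},\qquad|H/H'|\ \mathbb E\sum_{g\tilde g^{-1}\in H'}\nu_H(g)\nu_H(\tilde g)\le e^{k^{0.84}}.$$

*Proof.* For $\lambda\in\widehat H$, let $I_\lambda$ be generated by the vectors $u$ with $\lambda^u=1$ and $\|u\|_1\le k^2$. This subgroup is $G$-invariant, and $\lambda\in\Lambda(H,I_\lambda)$. Let $\mathcal I$ be the set of all the $I_\lambda$.

By Hadamard's inequality, a maximal independent set of such vectors generates a subgroup of index at most $k^{2m}$ in $I_\lambda$. So $I_\lambda$ is generated by at most $m+2m\log_2k$ of them. It follows that $|\mathcal I|\le\exp(k^{0.03})$.

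Let $\mathcal T$ be the event that $\mathcal R$ holds and that $J_I\ge kh_I(s)-k^{0.8}$ for all $I\in\mathcal I$. Put $\nu_H(g)=\mathbb P(X_t=g,\ \mathcal T\mid Z)$. The first bound follows from Lemma 5.3.

Take a second walk with the same $Z$ and independent clocks, and mark its quantities with tildes. We have $X_t\tilde X_t^{-1}\in H$ exactly when $f\tilde f^{-1}\in H$. In that case, (5) gives
$$|H/H'|\,\mathbf 1\{X_t\tilde X_t^{-1}\in H'\}=\sum_{\lambda\in\widehat H}\lambda(f\tilde f^{-1})\prod_a\lambda^{w_a-\tilde w_a}(V_a).$$
The events $\mathcal T$ and $\tilde{\mathcal T}$ do not depend on the $V_a$. Averaging over the $V_a$ kills the term $\lambda$ unless $\lambda^{w_a-\tilde w_a}=1$ for all $a$. On $\mathcal T\cap\tilde{\mathcal T}$, this forces $w_a-\tilde w_a\in I_\lambda$ for all $a$. So the second quantity in the lemma is at most
$$\sum_{I\in\mathcal I}|\Lambda(H,I)|\ \mathbb P\big(\mathcal T,\ w\equiv\tilde w\bmod I\big).$$

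Condition on $\tilde w$, which is independent of $w^0$, and sum over the possible values of $w-w^0$. This bounds each probability by $\exp(k^{0.83}-kh_I(s)+k^{0.8})$.

Finally, $|\Lambda(H,I)|\le m!\,e^{kh_I(s)}$. For proper $I$ this follows from $t>T^\sharp$. For $I=\mathbb Z^\Omega$ it holds because the characters in question are trivial on $K$. The second bound follows. ∎

Take the list $\mathcal L$ from Theorem 4. The subgroups in it have at most $D|\mathcal L|\le\exp(k^{0.51})$ conjugates in total. Let $\nu$ be the pointwise minimum of the measures $\nu_H$ over all these conjugates. Then $\nu\le\mu_t$ and $\mathbb E\,\nu(G)\to1$.

For $(H,\psi)\in\mathcal L$, let $\Theta$ be the sum over $\lambda\in\widehat H$ of the characters of $\operatorname{Ind}_H^G(\psi\otimes\lambda)$. The formula for induced characters gives
$$|\Theta(g)|\le\dim\psi\,|H/H'|\sum_{Hr\in H\backslash G}\mathbf 1\{g\in r^{-1}H'r\}.$$
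We also have
$$\sum_{\lambda\in\widehat H}\big\|\hat\nu\big(\operatorname{Ind}_H^G(\psi\otimes\lambda)\big)\big\|^2=\sum_{g,\tilde g}\nu(g)\nu(\tilde g)\,\Theta(g\tilde g^{-1}).$$
Hence Theorem 4 and Lemma 5.4 give
$$\mathbb E\sum_{d_\rho\le D}d_\rho\|\hat\nu(\rho)\|^2\le|\mathcal L|\,D^2e^{k^{0.84}}\le e^{k^{0.85}}.\tag{7}$$

For the large degrees, let $\nu_1\le\mu_{\varepsilon k}$ be the measure of Lemma 3.2 with $n=\lfloor\varepsilon k/2\rfloor$. Its mass tends to one, because $\varepsilon e^{-\varepsilon}>\varepsilon/2$ and $e^{-\varepsilon}>1/2$. Since $\ell=o(k\log k)$,
$$\mathbb E\sum_{d_\rho>D}d_\rho\|\hat\nu_1(\rho)\|^2\le|G|\,(4/k+1/D)^n\to0.\tag{8}$$

Now apply (2) to $\nu*\mu_{\varepsilon k}*\nu_1\le\mu_{T^\sharp+3\varepsilon k}$. The Fourier transform of each factor has operator norm at most one. The degrees above $D$ contribute $o(1)$ whp, by (8). The nontrivial representations of degree at most $D$ contribute at most $\exp(k^{0.86}-2\varepsilon k^{0.9})$ whp, by (7) and Lemma 5.2.

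So the distance from uniform at time $T^\sharp+3\varepsilon k$ tends to zero in probability. With Section 5.3, this proves the first assertion of Theorem 2.

### 5.5. Cutoff

If $\liminf T^\sharp/k>0$, cutoff at $T^\sharp$ follows at once.

Suppose that $T^\sharp=o(k)$ and $\log k=o(\ell)$. We claim that
$$\alpha(H)=o\big(k\log(1+m)\big),\qquad m=|G:H|,$$
uniformly in $H$. For $m>D$ this follows from $\ell=o(k\log k)$. For $m\le D$, take $I=0$ and $s=(T^\sharp+1)/k=o(1)$. Then $\alpha(H)\le kh_0(s)$, and $h_0(s)$ is at most $s\log(2m)$ plus the entropy of a Poisson variable of mean $s$. This proves the claim.

Substituting the claim into the definition of $T_H$ gives $T=o(k)$. Also $T\ge\ell/\log k\to\infty$. So Theorem 1 gives cutoff at $T$.

In general, every subsequence has a further subsequence of one of these two kinds. So there is cutoff at a median of $t_{\rm mix}(1/2)$. ∎

## 6. Proof of Theorem 3

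Let $\mathbb Z_2^r$ be the largest elementary abelian $2$-quotient of $G$. The next lemma uses the trace method of Ahlswede and Winter [AW].

**Lemma 6.1.** *For all $G$, all $k$ and all $s\ge25$,*
$$\mathbb E\sum_{\rho\ne1}d_\rho\|\hat\mu_{sk}(\rho)\|^2\le2^{r-k}\exp(ke^{-4s})+|G|\,(0.49)^k.$$

*Proof.* Put $L_a=1-\frac12(\rho(Z_a)+\rho(Z_a)^*)$. By Schur's lemma, $\mathbb Ee^{-2sL_a}$ is a scalar $\theta_\rho$. Applying (F5), one letter at a time, gives
$$\mathbb E\|\hat\mu_{sk}(\rho)\|^2\le\mathbb E\operatorname{tr}e^{-2s\sum_aL_a}\le d_\rho\theta_\rho^k.$$
Here $\theta_\rho=\mathbb Ee^{-2s(1-\xi)}$, where $\xi$ is the real part of a uniformly chosen eigenvalue of $\rho(Z_1)$.

The $2^r-1$ nontrivial real linear characters have $\theta_\rho=(1+e^{-4s})/2$. Every other nontrivial $\rho$ has $\mathbb E\xi=0$ and $\mathbb E\xi^2=\frac12+\frac{\iota}{2d_\rho}\le\frac34$, where $\iota$ is the Frobenius–Schur indicator. By Cantelli's inequality, $\mathbb P(\xi\ge0.9)\le0.75/1.56<0.481$. So $\theta_\rho\le0.481+e^{-s/5}\le0.49$. ∎

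If $Z$ does not generate $G$, the sum in Lemma 6.1 is at least $1$. Apply the lemma with $\lceil\max\{r,\,0.98\log_2|G|\}\rceil+2$ generators and let $s\to\infty$. The right side becomes less than $1$, so
$$\operatorname{rk}(G)\le\max\{r,\ 0.98\log_2|G|\}+3.\tag{9}$$

**Cutoff.** Assume the hypotheses of Theorem 3, and pass to a subsequence along which $r/k$ converges. If the limit is less than $1$, then Theorem 2 applies, by (9).

Otherwise $\Delta=k-r$ satisfies $1\ll\Delta\ll k$. We claim that there is cutoff at
$$\frac k4\log\frac k{k-r}.\tag{10}$$
For $s=\frac{1+\varepsilon}4\log(k/\Delta)$ we have $ke^{-4s}=o(\Delta)$. So Lemma 6.1 and (2) give the upper bound.

For $s=\frac{1-\varepsilon}4\log(k/\Delta)$ we have $ke^{-4s}\gg\Delta$. Given $Z$, the image of $X_{sk}$ in $\mathbb Z_2^r$ is determined by the set of letters used an odd number of times. The size of this set is binomial with parameters $k$ and $(1-e^{-2s})/2$, so whp it is at most $k/2-ke^{-2s}/4$. By Hoeffding's inequality, there are at most $2^k\exp(-ke^{-4s}/8)=o(2^r)$ such sets. This gives the lower bound.

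**Comparison with $\mathbb Z_2^N$.** Passing to a quotient cannot increase the mixing time, so we may take $N=\lceil\log_2|G|\rceil$. Pass to a further subsequence along which $N/k$ converges.

If $N=o(k)$, Theorem 1 applies to both groups. Monotonicity of $T_H$ gives $T(G,k)\le T(\mathbb Z_2^N,k)$.

Otherwise, let $h^{(2)}(s)$ be the entropy of a Bernoulli variable with parameter $(1+e^{-2s})/2$. Define $T_W$ by $kh^{(2)}(T_W/k)=N\log2$. Then $\liminf T_W/k>0$. If $N\sim k$, then $T_W\sim\frac k4\log\frac k{k-N}$.

We claim that $h_I\ge h^{(2)}$ for every admissible pair. Let $\varphi$ be the real part of the Fourier transform of one step of $W$ modulo $I$. It takes values in $[-1,1]$. Its Haar mean is zero, because a proper invariant subgroup $I$ contains no basis vector. By Fourier inversion and convexity, every atom of $W_s$ modulo $I$ has mass at most
$$\int e^{-s(1-\varphi)}\le\frac{1+e^{-2s}}2.$$
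So this law is majorized by the Bernoulli law above, which proves the claim.

Hence $T^\sharp\le T_W$ for every group of order at most $2^N$. Equality holds for $\mathbb Z_2^N$, as one sees by taking $H$ to be the whole group and $I=2\mathbb Z$. By Theorem 2 or by (10), the group $\mathbb Z_2^N$ has cutoff at $T_W$. By the same two results and $r\le N$, the mixing time of $G$ is at most $(1+o(1))T_W$ whp. ∎
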